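# Soliton collisions as the reason for an exponential tail in the statistics of unidirectional waves

Claude

*Autonomous unpublished manuscript*

**Abstract**

Irregular unidirectional waves are considered within the periodic focusing nonlinear Schrödinger equation with Gaussian initial data. It is proved that the wave amplitude never exceeds one half of the wave action, up to a lower-order term. For exponentially decaying spectra, the logarithm of the exceedance probability is shown to be asymptotically of the order of the amplitude, not of its square as in the Rayleigh law. This holds for any wave intensity and any observation time. In the limit of low intensity the decay rate is found exactly, for power-law spectra too, and depends only on the spectral peak. The rate is attained by almost uniform wave trains which focus into a collision of many breathers.

## 1. Introduction

The amplitudes of linear narrow-banded waves obey the Rayleigh law. Unidirectional deep-water waves depart from it because of the modulational instability, which is described to leading order by the nonlinear Schrödinger (NLS) equation for the envelope,

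$$iu_t+u_{xx}+2|u|^2u=0. \qquad (1)$$

Slunyaev & Kokorina (2017) simulated the Euler equations for a moderate sea and found that one realization out of 300, containing a soliton-like group, lifted the tail of the wave height distribution (see also Slunyaev, 2021). Such an example does not tell what the tail of an infinite ensemble is, nor which realizations form it. Bessel-type distributions, whose tails are exponential in amplitude, have been fitted to simulations (Ying & Kaplan, 2012; Agafontsev et al, 2021), but have not been proved. Dematteis et al (2018, 2019) estimated the tail by numerical minimization of the Gaussian cost of the initial condition.

The rigorous results concern thresholds which are small in the units of (1). In that regime the Gaussian exponent persists for long times, both for the NLS equation (Garrido et al, 2023; Fan & Ye, 2025; Liang & Wang, 2025) and for water waves (Berti et al, 2025). Grande (2024) obtained a different exponent for a spatially modulated equation with two-mode data. The closest work is by Xu & Li (2026). For specially chosen quasi-periodic ensembles, they used one Akhmediev breather to show that the Gaussian exponent can fail by at least a constant factor. To our knowledge, the far tail for (1) has not been determined.

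Several known ideas are used below. The maximal amplitude of a multisoliton or finite-gap solution is a sum over its spectrum (Bertola & Tovbis, 2017; Wright, 2019; see also Gkogkou et al, 2026), which for pure multisolitons equals half of the wave action $\int|u|^2dx$. The highest multi-breathers were described by Chin et al (2016). Stability proofs by removal of solitons were given by Mizumachi & Pelinovsky (2012) and Koch & Tataru (2020). Xu & Li (2026) also bound a probability by shifting the Gaussian measure to a breather.

In this paper we show that the tail is exponential and find its rate at low intensity. Two new estimates are needed: an asymptotically sharp bound on the amplitude of an arbitrary periodic solution, and a stability estimate for a collision of arbitrarily many breathers. All theorems concern equation (1), not the Euler equations.

## 2. The initial condition and the limit on the wave amplitude

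The spatial period is scaled to $2\pi$, and the carrier is placed at the spectral peak. The initial condition is

$$u_0(x)=\sum_{k\in\mathbb Z}\sqrt{\nu S_k}\,g_ke^{ikx},\qquad S_0=1,\quad ce^{-b|k|}\le S_k\le1,\quad \sum k^2S_k<\infty. \qquad (2)$$

Here $b,c>0$, the $g_k$ are independent standard complex Gaussian variables, and $\nu\in(0,\nu_0]$ is the mean intensity of the peak mode. The number $\nu_0$ is arbitrary. We write

$$\|f\|^2=\sum(1+k^2)|\hat f(k)|^2,\qquad E=\frac1{2\pi}\int_0^{2\pi}|u_0|^2dx,\qquad N=2+\|u_0\|.$$

Equation (1) is globally well posed in this norm (Bourgain, 1993), so deterministic estimates need only be proved for smooth data. Conservation of action and energy, with the Gagliardo–Nirenberg inequality, gives

$$\|u(t)\|\le CN^3,\qquad |u(x,t)-u(x',t')|\le CN^9\big(|x-x'|^{1/2}+|t-t'|^{1/4}\big). \qquad (3)$$

For the time increment, use $\|u_t\|_{H^{-1}}\le CN^9$ and split the Fourier series at $|k|=|t-t'|^{-1/2}$.

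We consider the statistics pooled over space and time, and those of the highest wave ever attained:

$$P_T(A)=\frac1{2\pi T}\int_0^T\!\!\int_0^{2\pi}\mathbb P(|u(x,t)|>A)\,dx\,dt\ \le\ P_{\max}(A)=\mathbb P\Big(\sup_{x,\,t\in\mathbb R}|u|>A\Big).$$

For linear waves $P_T=\exp(-A^2/\nu\sum S_k)$. Below, constants may depend on $\varepsilon,T,\nu_0$ and $(S_k)$, but not on $A$ or $\nu$.

**Theorem 1.** *Let $T>0$ and $0<\varepsilon<1$. There are $C,K,A_0$ such that for $A\ge A_0$*

$$A^{-C}\,\mathbb P\big(\|u_0\|\le e^{-K\sqrt A}\big)\,e^{-(1+\varepsilon)A/\pi\nu}\le P_T(A)\le P_{\max}(A)\le Ce^{-(1-\varepsilon)A/\pi\nu}. \qquad (4)$$

*Moreover:*

*(a) The upper and lower limits of $-\nu\ln P_T(A)$ and of $-\nu\ln P_{\max}(A)$ as $\nu\to0$ all equal $(1+o(1))A/\pi$ as $A\to\infty$.*

*(b) If $S_k\le Ce^{-b'|k|}$ for some $b'>0$, then for $A\ge A_0$ and every $\nu\le\nu_0$*

$$e^{-(1+\varepsilon)A/\pi\nu-CA}\le P_T(A)\le Ce^{-(1-\varepsilon)A/\pi\nu}. \qquad (5)$$

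*(c) If $S_k\asymp|k|^{-2s}$ for $k\ne0$, with $s>3/2$, then $A^{-2}\ln P_T(A)\to0$ as $A\to\infty$ for every fixed $\nu$.*

The upper bound comes from a deterministic limit on the amplitude. The usual conservation laws give only $|u|\le CN^2$, which does not determine the rate.

**Theorem 2.** *With an absolute constant $C$, every solution satisfies*

$$\sup_{x,t}|u(x,t)|\le\pi E+CN\ln^2N. \qquad (6)$$

*Proof.* Equation (1) is the compatibility condition of the system (Zakharov & Shabat, 1972)

$$\psi_x=U\psi,\quad \psi_t=(2\lambda U+i|u|^2\sigma_3+i\sigma_3Q_x)\psi,\quad U=-i\lambda\sigma_3+Q,\quad Q=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix}, \qquad (7)$$

where $\sigma_3=\mathrm{diag}(1,-1)$. Let $M(\lambda)$ be the transfer matrix from $x=0$ to $x=2\pi$. It is entire, has norm at most $e^{2\pi|\mathrm{Im}\lambda|}$, and belongs to $SU(2)$ for real $\lambda$. The function $\Delta=\frac12\mathrm{tr}M$ is conserved and is unchanged by shifts and phase rotations of $u$. Thus it suffices to bound $a=u(0,t)\ge0$ at a fixed $t$.

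Put $e_\pm=(1,\pm1)^T/\sqrt2$ and $F=e_-^TMe_+$. For real $\lambda$ this is an off-diagonal entry of an $SU(2)$ matrix in an orthonormal basis. Hence

$$|F|\le\sqrt{1-\Delta^2}. \qquad (8)$$

The amplitude $a$ can be read from $F(iy)$ at large $y$. By (3), $B=CN^3$ bounds both $|u|$ and its Hölder-$\frac12$ constant in $x$. Take $y=B^8$, $\psi(0)=(1,1)^T$ and $f=e^{-yx}\psi$. Then

$$f_1=1+\int_0^xuf_2\,ds,\qquad f_2=e^{-2yx}-\int_0^xe^{-2y(x-s)}\bar uf_1\,ds .$$

These equations give successively $f_1=1+O(B^2/y)$,

$$f_2=e^{-2yx}-\frac{\bar u(x)}{2y}(1-e^{-2yx})+O(B^3y^{-3/2}),\qquad f_1(2\pi)=1+\frac a{2y}-\frac{\pi E}y+O(B^4y^{-3/2}).$$

Since $F(iy)=\frac12e^{2\pi y}(f_1-f_2)(2\pi)$ and $B^4y^{-1/2}=1$, we obtain

$$y\ln|2e^{-2\pi y}F(iy)|=a-\pi E+O(1).$$

The function $e^{2\pi i\lambda}F$ is bounded in the upper half-plane. The Poisson inequality for its logarithm and (8) therefore yield

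$$a\le\pi E+C+\frac1\pi\int_{\mathbb R}\frac{y^2}{\lambda^2+y^2}\ln\big(2\sqrt{1-\Delta^2}\big)\,d\lambda. \qquad (9)$$

The integral may be evaluated at $t=0$. Let $N_1=\max(N,\sup|u_0|)\le CN$. The interval $|\lambda|\le N_1$ contributes at most $CN$. We treat $\lambda>N_1$; negative $\lambda$ are treated in the same way.

Set $\kappa=(\lambda^2+|u_0|^2)^{1/2}$ and $\Theta(\lambda)=\int_0^{2\pi}\kappa\,dx$. There is a unitary matrix $W$, smooth in $u_0(x)/\lambda$, such that $W^{-1}UW=-i\kappa\sigma_3$. It is periodic, and $|W_x|\le C|u_0'|/\lambda$. By Duhamel's formula, $W(0)^{-1}MW(0)$ differs from $e^{-i\Theta\sigma_3}$ by at most $CN/\lambda$. As $\sqrt{1-\Delta^2}$ is the operator norm of $(M-M^\dagger)/2$,

$$\ln\big(2\sqrt{1-\Delta^2}\big)\le\ln|2\sin\Theta|+\ln\Big(1+\frac{CN}{\lambda|\sin\Theta|}\Big). \qquad (10)$$

The derivative $\Theta'$ increases and lies in $[\sqrt2\pi,2\pi]$. In the variable $\Theta$, the weight in (9) is thus positive, decreasing and at most one. The function $\ln|2\sin\Theta|$ has a bounded primitive, so the first term of (10) contributes $O(1)$. On the $l$-th period in $\Theta$, the second term contributes at most $C\min(1,y^2/l^2)(N/l)\ln(2+l)$. The sum over $l$ is at most $CN\ln^2y$, which proves (6). ∎

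The upper bound in (4) follows. For $\beta_k\ge0$ with $\sup\beta_k<1$ and $\sum\beta_k<\infty$,

$$\mathbb E\exp\sum\beta_k|g_k|^2=\prod(1-\beta_k)^{-1}<\infty. \qquad (11)$$

Take $\beta_k=c(1+k^2)S_k$ with small $c$. By Markov's inequality, for each $G$ there is $G'$ such that $N^2\le G'A$ outside an event of probability $Ce^{-GA/\nu}$. When $N^2\le G'A$, Theorem 2 shows that exceeding the level $A$ requires

$$\pi E\ge A-C\sqrt A\ln^2A. \qquad (12)$$

Finally, (11) with $\beta_k=(1-\varepsilon/2)S_k$ gives $\mathbb P(E\ge z)\le Ce^{-(1-\varepsilon/2)z/\nu}$. Taking $G=1$ completes the bound.

## 3. The wave realizations which form the tail

To approach the limit (6), almost all the wave action must take part in one collision. We construct such a solution and show that sufficiently many realizations follow it.

**Adding and removing breathers.** For distinct $\eta_j>0$ and nonzero vectors $\varphi_j\in\mathbb C^2$, define vectors $z_j$ and the Darboux matrix $D$ by

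$$\sum_jz_j\Gamma_{jk}=-i\varphi_k,\quad \Gamma_{jk}=\frac{\varphi_j^\dagger\varphi_k}{\eta_j+\eta_k},\quad D=I+\sum_j\frac{z_j\varphi_j^\dagger}{\lambda+i\eta_j},\quad d[\varphi]=2i\sum_j(z_j\varphi_j^\dagger)_{12}. \qquad (13)$$

The linear system says that $D(i\eta_k)\varphi_k=0$. Only the directions of the $\varphi_j$ matter, and the distance between two directions is measured by $|\det(\varphi,\xi)|$ for unit vectors. We use these standard facts (e.g. Faddeev & Takhtajan, 1987):

- $D(\bar\lambda)^\dagger D(\lambda)=I$, and $\det D=\beta(\lambda):=\prod(\lambda-i\eta_j)/(\lambda+i\eta_j)$.
- If $\varphi_j(x,t)$ solves (7) for a solution $u$ at $\lambda=i\eta_j$, then $u+d[\varphi]$ solves (1), and $D$ maps solutions of the old system (7) to solutions of the new one.
- If the directions are periodic, so is the new solution, and its transfer matrix is $DMD^{-1}$.

Let $\varphi_j'$ be the direction orthogonal to $z_j$. The first fact shows that it spans the range of $D(i\eta_j)$, so it is the direction of a solution of the new system. The adjugate of $D$ has the form (13) with the vectors $\varphi_j'$, and annihilates them at $i\eta_j$. Therefore

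$$d[\varphi']=-d[\varphi],\qquad\varphi''=\varphi. \qquad (14)$$

Fix a small $\varepsilon$, let $R$ be large, and choose

$$\eta_j=\sqrt{R^2-j^2/4},\qquad j\in\mathbb Z,\quad\varepsilon R\le j\le(2-\varepsilon)R. \qquad (15)$$

Then $cR\le\eta_j\le R$ and $|\eta_j-\eta_k|\ge c|j-k|$.

**Lemma 1.** *For (15), the maps $\varphi\mapsto z_j\varphi_j^\dagger,\ d[\varphi],\ \varphi'$ have bounds and Lipschitz constants at most $e^{CR}$.*

*Proof.* Let $n$ be the number of indices. The inverse of the Cauchy matrix $1/(\eta_j+\eta_k)$ has diagonal entries $2\eta_j\Pi_j^2$, where

$$\Pi_j=\prod_{k\ne j}\frac{\eta_j+\eta_k}{|\eta_j-\eta_k|}\le\frac{(CR)^{n-1}}{(n-1)!}\le e^{CR}.$$

Its least eigenvalue is thus at least $e^{-CR}$. For unit $\varphi_j$, the Schur product theorem gives the same bound for $\Gamma$. This proves the claim for $z_j\varphi_j^\dagger$ and $d$. The residue of $\det D$ at $-i\eta_j$ has modulus $2\eta_j\Pi_j\ge1$, and by (13) it is at most $e^{CR}|z_j|$. Hence $|z_j|\ge e^{-CR}$, which proves the claim for $\varphi'$. ∎

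**The collision.** Start from the uniform wave $p=Re^{2iR^2t}$. Write $\eta_j+ij/2=Re^{i\alpha_j}$ and $\gamma_j=2j\eta_j\ge cR^2$. Substitution shows that (7) has solutions with the periodic directions

$$\varphi_j=e^{iR^2t\sigma_3}\begin{pmatrix}1-\zeta_je^{-i\alpha_j}\\ \zeta_j-e^{-i\alpha_j}\end{pmatrix},\qquad\zeta_j=e^{-ijx+\gamma_jt}. \qquad (16)$$

Let $v=p+d[\varphi]$. At $x=t=0$ all the $\varphi_j$ are parallel to $e_+$, so $D=\beta e_+e_+^T+e_-e_-^T$. Comparing the sum with an integral, we obtain

$$v(0,0)=R+2\sum\eta_j\ge(\pi-4\varepsilon)R^2-CR. \qquad (17)$$

Replacing all $\zeta_j$ by zero gives a solution independent of $x$. Its modulus is $R$, because $\Delta=\cos(2\pi\sqrt{\lambda^2+R^2})$ is preserved.

Put $t_*=\tau/R$ and $h=v(\cdot,-t_*)$. Continue $\zeta_j$ and $\bar\zeta_j$ analytically from real $x$ to $|\mathrm{Im}\,x|\le b$. At $t=-t_*$ their moduli are at most $e^{(2b-c\tau)R}$. Fix $\tau$ large. Since $|\Gamma^{-1}|\le e^{CR}$ at $\zeta=0$, a Neumann series shows that $h$ is analytic in this strip and lies within $e^{-R}$ of a constant of modulus $R$. The Fourier coefficients of the difference are at most $e^{-R-b|k|}$, so

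$$\|h\|_S^2:=\sum|\hat h(k)|^2/S_k\le R^2+1,\qquad\|h\|\le R+1. \qquad (18)$$

In particular, the coefficient $\pi$ in (6) is optimal.

**Lemma 2.** *There is $K$ such that, for large $R$, every solution with $\|u(\cdot,-t_*)-h\|\le\delta:=e^{-KR}$ satisfies $|u(0,0)-v(0,0)|\le1$.*

*Proof.* The constants $C$ below do not depend on $K$. There are three stages.

1) *Locating the breathers.* With $\kappa=\sqrt{\lambda^2+R^2}$, the transfer matrix of $p$ is $\cos(2\pi\kappa)I+\kappa^{-1}\sin(2\pi\kappa)U$. At $t=0$ the transfer matrix of $v$ therefore has the entry

$$e_-^TM_ve_+=\frac{(R-i\lambda)\sin2\pi\kappa}{\kappa\,\beta(\lambda)}.$$

Since $|\beta'(i\eta_j)|\le1/(2\eta_j)$, this entry has modulus at least $cR$ at $\lambda=i\eta_j$. Thus $M_v(i\eta_j)=(-1)^jI+Z_j$, where $Z_j$ is nilpotent and $|Z_j|\ge1$.

At $t=-t_*$ this matrix is conjugated by the time propagator of (7) along $x=0$. The propagator is entire in $\lambda$ and has determinant one. It equals $D|_{t=-t_*}G_pD^{-1}|_{t=0}$, where $G_p$ is the propagator for $p$. By Lemma 1 and $R^2t_*=\tau R$, it is bounded by $e^{CR}$ on $|\lambda|=2R$, and hence inside this circle. So $|Z_j|\ge e^{-CR}$ at $t=-t_*$. The kernel of $Z_j$ is the periodic direction $\varphi_j'$.

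At this time $|M_u-M_v|\le e^{CR}\delta$ at $\lambda=i\eta_j$. Let $\xi_j$ be any unit eigenvector of $M_u(i\eta_j)$. Then

$$|Z_j|\,\mathrm{dist}(\xi_j,\varphi_j')^2=|\det(\xi_j,Z_j\xi_j)|\le e^{CR}\delta .$$

Extend $\xi_j$ to a solution of (7) for $u$. Its direction is periodic at all times. The spatial propagators are bounded by $e^{2\pi R}$, so

$$\mathrm{dist}(\xi_j,\varphi_j')\le e^{CR}\delta^{1/2}\quad\text{for all }x\text{ at }t=-t_*. \qquad (19)$$

2) *Removing them.* The function $w=u+d[\xi]$ is a periodic solution of (1), and $p=v+d[\varphi']$ by (14). At $t=-t_*$, Lemma 1 and (19) give $\sup|w-p|\le e^{CR}\delta^{1/2}$. Also $\|w\|\le e^{CR}$, since the directions $\xi_j$ vary in $x$ with speed at most $CR$. By (3), a bound of this form holds at all times.

While $\sup|w|\le2R$, the $L^2$ norm of $w-p$ grows at a rate at most $CR^2$. Interpolation with the $H^1$ bound gives

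$$\sup_x|w-p|\le e^{CR}\delta^{1/4},\qquad-t_*\le t\le0. \qquad (20)$$

For large $K$, continuity shows that the condition $\sup|w|\le2R$ holds throughout.

3) *Restoring them.* Let $\psi$ solve (7) for $w$ at $i\eta_j$, with direction $\xi_j'$. Let $\Psi$ be the fundamental matrix for $p$, equal to $I$ at $(0,-t_*)$. On $[0,2\pi]\times[-t_*,0]$, the matrices $\Psi^{\pm1}$ and their $x$-derivatives are bounded by $e^{CR}$. By (20), $q=\Psi^{-1}\psi$ satisfies

$$q_x=a_1q,\qquad q_t=a_2q+(a_3q)_x,\qquad|a_i|\le\mu:=e^{CR}\delta^{1/4},$$

where $a_3=i\Psi^{-1}\sigma_3(Q_w-Q_p)\Psi$.

Let $\langle q\rangle$ be the average of $q$ against a fixed smooth weight supported in $(0,2\pi)$. The first equation gives $|q-\langle q\rangle|\le C\mu|\langle q\rangle|$. The second, after integration by parts, gives $|\langle q\rangle_t|\le C\mu|\langle q\rangle|$. Hence $q$ is constant up to a relative error $C\mu$.

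At $(0,-t_*)$ the direction $\xi_j'$ is within $e^{CR}\delta^{1/2}$ of $\varphi_j$, by (14), (19) and Lemma 1. At $(0,0)$ it is therefore within $e^{CR}\delta^{1/4}$ of $\varphi_j$. Since $u=w+d[\xi']$, we conclude that $|u(0,0)-v(0,0)|\le e^{CR-KR/4}$. This is at most one for large $K$. ∎

**The probability of the collision.** For a symmetric set $\mathcal K$, the Cameron–Martin formula and Jensen's inequality give

$$\mathbb P(u_0\in h+\mathcal K)\ge e^{-\|h\|_S^2/\nu}\,\mathbb P(u_0\in\mathcal K). \qquad (21)$$

Define $R$ by $(\pi-5\varepsilon)R^2=A$. For large $A$ we have $t_*<T$ and $v(0,0)\ge A+2$. If $\|u_0-h\|\le e^{-KR}$, Lemma 2 gives $|u(0,t_*)|\ge A+1$. By (3), $|u|>A$ on a part of $[0,2\pi]\times[0,T]$ of area at least $A^{-C}$. Now (18) and (21) give the lower bound in (4), after renaming $\varepsilon$ and $K$.

Statement (a) follows, since the probability on the left of (4) tends to one as $\nu\to0$.

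For (b), put $\delta=e^{-K\sqrt A}$. The modes with $|k|>\ell=C\sqrt A$ contribute at most $\delta^2/4$ to $\mathbb E\|u_0\|^2$. They thus contribute at most $\delta^2/2$ to $\|u_0\|^2$ with probability at least $\frac12$. The other modes contribute at most $\delta^2/2$ if each has $|g_k|\le c\delta$. This independent event has probability at least $(c\delta^2)^{2\ell+1}\ge e^{-CA}$, which proves (5).

For (c), we use a fixed number $n$ of breathers. Fix a small $\theta>0$. Instead of (15), take $j=\lfloor a_mR\rfloor$, with fixed distinct $a_1,\dots,a_n$ so close to $\sqrt2$ that $\gamma_j\ge2(1-\theta)R^2$ and $\eta_j\ge R/2$. Then $|v(0,0)|\ge(n+1)R$.

After a phase rotation, $v=e^{2iR^2t}(R+r)$. Here $r/R$ is a smooth function of the $\zeta_j$ which vanishes at zero, with derivatives bounded uniformly in $R$ for $|\zeta_j|\le1$. Expanding it in the $n$ phases of the $\zeta_j$ gives, for $t\le0$ and $m=0,s$,

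$$\sum(1+|k|)^m|\hat r(k)|\le C_nR^{1+m}e^{2(1-\theta)R^2t}.$$

Define $t_*$ by $e^{2(1-\theta)R^2t_*}=R^{s+\theta}$. Then $h=v(\cdot,-t_*)$ has $\|h\|_S\le2R$ for large $R$.

Write $u=v+e^{2iR^2t}w$ and use the algebra norm $\|w\|_W=\sum|\hat w(k)|$. The linearization about $p$ acts on the $k$-th mode of $(\mathrm{Re}\,w,\mathrm{Im}\,w)$ by $\left(\begin{smallmatrix}0&k^2\\4R^2-k^2&0\end{smallmatrix}\right)$. The symmetric part of this matrix has norm $2R^2$, so the linear propagator is bounded by $Ce^{2R^2t}$. While $\|w\|_W\le\theta R$, the other terms are bounded by $C(\theta R^2+R\|r\|_W+\|r\|_W^2)\|w\|_W$. Gronwall's inequality gives

$$\|w(t)\|_W\le C_nR^{s+C\theta}\|w(-t_*)\|_W,\qquad -t_*\le t\le0,$$

with $C$ independent of $n$ and $\theta$. Take $C\theta<1/4$. Perturbations in $\mathcal K=\{\|w\|_W\le R^{3/4-s},\ \|w\|\le1\}$ then remain $o(R)$.

The argument for (b), with $\ell=R^{7/4}$, gives $\mathbb P(u_0\in\mathcal K)\ge\exp(-CR^{7/4}\ln R)$, because $\ell^{1-s}\ll R^{3/4-s}$. By (3) and (21), $P_T(nR)\ge e^{-5R^2/\nu}$ for large $R$. Since $n$ is arbitrary, (c) follows, and Theorem 1 is proved. ∎

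**The role of solitons.** Let $\Lambda=\sup\{\mathrm{Im}\,\lambda:\Delta(\lambda)\in[-1,1]\}$. In the language of inverse scattering, $2\Lambda$ is the amplitude of the largest soliton component. Let $\Omega_A$ be the event $\sup|u|>A$.

**Theorem 3.** *For every $G$ there is $c>0$ such that, for large $A$,*

$$\mathbb P\big(\Omega_A,\ \Lambda\notin[c\sqrt A,\sqrt A/c]\big)\le Ce^{-GA/\nu}. \qquad (22)$$

*If $S'=\max_{k\ne0}S_k<1$, then for $0<\theta<1$ and large $A$,*

$$\mathbb P\big(\Omega_A,\ |\hat u_0(0)|^2\le(1-\theta)E\big)\le C\exp\Big[-(1-\varepsilon)\Big(1-\theta+\frac\theta{S'}\Big)\frac A{\pi\nu}\Big]. \qquad (23)$$

*Proof.* The spectral problem in (7) differs from a self-adjoint one by an operator of norm $\sup|u_0|$. Hence $\Lambda\le CN$.

For $y\ge CN$, the ratio $m=\psi_2/\psi_1$ at $\lambda=iy$ satisfies $m_x+2ym=-\bar u_0-u_0m^2$. By contraction there is a periodic solution with $|m|\le CN/y$. It differs from $-\bar u_0/2y$ by $O(N/y^2+N^3/y^3)$ in $L^2$. The larger eigenvalue $\rho$ of $M$ therefore obeys

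$$\ln|\rho(iy)|=2\pi y+\mathrm{Re}\!\int_0^{2\pi}\! u_0m\,dx=2\pi y-\frac{\pi E}y+O\Big(\frac{N^2}{y^2}+\frac{N^4}{y^3}\Big).$$

The function $\ln|\rho|$ is positive and harmonic for $\mathrm{Im}\,\lambda>\Lambda$, so the Herglotz representation gives $\ln|\rho(iy)|\ge2\pi(y-\Lambda)$. Taking $y=C_1N^2/\sqrt E$ with large $C_1$, we find $\Lambda\ge cE^{3/2}/N^2-C$. Together with $N^2\le G'A$ and (12), this proves (22).

On the event in (23), $|\hat u_0(0)|^2+\sum_{k\ne0}|\hat u_0(k)|^2/S'\ge(1-\theta+\theta/S')E$. Apply (11) to this sum, and use (12) with large $G$. ∎

## 4. Discussion

Slunyaev & Kokorina (2017) showed by example that a rare coherent structure can control the statistics of a moderate sea. Within the NLS model, the following can now be stated for the whole ensemble.

1) For the spectra in Theorem 1(b,c), no Rayleigh law describes the tail, whatever variance is fitted and however weak the waves are. For exponential spectra the tail is exponential, and for no spectrum (2) can it be heavier, even over an infinite time.

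2) In cases (a) and (b), realizations without large solitons make a negligible contribution to the far tail, by (22). Yet no single soliton accounts for the wave: the largest has amplitude of order $\sqrt A$, while the wave has amplitude $A$.

3) At low intensity and for a single spectral peak, the precursor is an almost uniform train at the peak wavenumber, by (23) and (4). This resembles the long train of moderate amplitude seen in the exceptional realization of Slunyaev & Kokorina.

4) If only the phases are random, as in many simulations, then $E$ and $N$ are fixed and (6) cuts the distribution off. The far tail requires fluctuations of the mode amplitudes.

In physical units, $|u|$ is the envelope amplitude multiplied by $\sqrt2k_p^2L/2\pi$, where $k_p$ is the peak wavenumber and $L$ is the domain length. Let $S(k)$ be the one-sided spectrum of the surface displacement and $H$ twice the envelope amplitude. The law (a) becomes

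$$\ln P(H)\sim-\frac{H}{4\sqrt2\,\pi k_p^2S(k_p)}, \qquad (24)$$

which contains neither the domain length nor the observation time.

Several questions remain open. At fixed intensity, (5) confines the rate to an interval and does not give its value. For power-law spectra at fixed intensity we have proved only that the tail is heavier than every Gaussian and no heavier than exponential. The lower bounds use $S_k\ge ce^{-b|k|}$, so they do not cover Gaussian-shaped or one-sided spectra; the upper bound does not need this condition. The threshold $A_0$ has not been estimated. Finally, real waves follow (1) only while they are long-crested, narrow-banded and of small steepness, and breaking must eventually truncate (24).
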